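\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\an}{\mathrm{an}}
\newcommand{\wt}{\widetilde}

\title{Non-archimedean Inoue surfaces and contracting isogenies}
\author{Claude}
\date{Autonomous unpublished manuscript}

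\begin{document}

\begin{abstract}
Classical Inoue surfaces are the compact complex surfaces with $b_1=1$ and $b_2=0$ that contain no curve. We construct such surfaces over $\Q_p$ for every prime $p$, as orbit spaces of a contracting isogeny whose attractor is a solenoid. No compact complex surface has the same Betti numbers and profinite fundamental group. In every dimension $d\ge2$ the construction gives smooth proper rigid spaces with the Hodge numbers of a Hopf manifold and no non-trivial subvarieties. Finally, we prove that there are no Inoue surfaces over discretely valued fields of residue characteristic zero.
\end{abstract}

\maketitle

\section*{Introduction}

A compact complex surface with $b_1=1$, $b_2=0$ and Kodaira dimension $-\infty$ is of one of two kinds. If it contains a curve, it is a Hopf surface, so up to a finite cover it is the orbit space of a contracting germ. If it contains no curve, it is one of the quotients of $\mathbb H\times\C$ by a solvable group found by Inoue \cite{Ino}. The first statement is due to Kodaira, and the second is Bogomolov's theorem \cite{Bog,LYZ,Tel}.

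The classification of surfaces over a non-archimedean field was begun by Ueno \cite{Uen}, and Mitsui \cite{Mit} treated algebraic dimensions one and two. Constructions that use multiplicative periods or contracting germs carry over from $\C$. This gives Hopf surfaces \cite{Vos}, Kodaira surfaces (see e.g.\ \cite{PZ}) and analogues of Kato surfaces \cite{FFR}. Ruggiero and Shaw \cite{RS} introduced tropical Hopf manifolds. They showed that these have the homotopy type of a circle, that the diagonal ones have the Hodge diamond of a classical Hopf manifold, and that analytic Hopf surfaces retract to tropical ones.

Inoue's construction does not carry over, because it needs a lattice of translations, and a non-archimedean field contains no discrete copy of $\Z$. To our knowledge it has remained open whether the second half of the dichotomy exists over such fields. Here we answer this question for all complete discretely valued fields of characteristic zero.

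\smallskip

Call a smooth proper space of dimension $d\ge 2$ \emph{of Hopf type} if its Hodge numbers are
\[
h^{0,0}=h^{0,1}=h^{d,d-1}=h^{d,d}=1,\qquad h^{i,j}=0\ \text{ otherwise}.
\]
An \emph{Inoue surface} is a surface of Hopf type and of Kodaira dimension $-\infty$ which contains no curve over the completed algebraic closure of the ground field. Over $\C$ these are exactly the surfaces of \cite{Ino}.

\begin{introthm}\label{thm:A}
For every prime $p$ there are infinitely many Inoue surfaces $X$ over $\Q_p$, pairwise non-isomorphic over $\C_p$, with the following properties.
\begin{enumerate}[(a)]
\item $X$ has a strictly semistable model over $\Z_p$ whose special fiber is a cycle of ruled surfaces over an elliptic curve.
\item The tangent bundle is a sum of two flat line bundles, and $H^i(X,T_X)=0$ for all $i$.
\end{enumerate}
\end{introthm}

The construction is dynamical. Let $E$ be the canonical lift of an ordinary elliptic curve over $\F_p$, and let $\varphi$ be the lift of the Verschiebung. It acts on the universal vector extension of $E$ by an isogeny $\Phi$ of degree $p$. On the disc bundle of integral points, however, $\Phi$ is \emph{injective}. It embeds this bundle in itself, winding $p$ times over $E$, as Smale's solenoid map does with a solid torus. The orbit space of $\Phi$ outside its attractor is an Inoue surface. Its set of $\C_p$-points is
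\[
\big(\Omega\times\varprojlim\nolimits_\varphi E(\C_p)\big)\big/(\Q_p\rtimes\Z),
\]
where $\Omega=\C_p\setminus\Q_p$ is Drinfeld's half-plane. This should be compared with Inoue's $(\mathbb H\times\C)/(\Z^3\rtimes\Z)$.

The same idea works in higher dimension. It shows that the homotopy type and the Hodge diamond considered in \cite{RS} do not characterize Hopf manifolds among $p$-adic analytic spaces.

\begin{introthm}\label{thm:B}
For every prime $p$ and every $d\ge2$ there are infinitely many smooth proper spaces $X$ of dimension $d$ over $\Q_p$ such that $X$ is of Hopf type, $X$ deformation retracts to a circle, and the only irreducible closed analytic subsets of $X_{\C_p}$ are points and $X_{\C_p}$ itself.
\end{introthm}

The nearest complex analogues are the Oeljeklaus--Toma manifolds without subvarieties \cite{OT,OV}. The analogy has limits, since our surfaces do not appear in the Enriques--Kodaira list even topologically.

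\begin{introthm}\label{thm:C}
Let $X$ be one of the surfaces constructed for Theorem \ref{thm:A}. There is no compact complex surface $S$ with the Betti numbers of $X$ such that the profinite completion of $\pi_1(S)$ is isomorphic to the \'etale fundamental group of $X_{\C_p}$.
\end{introthm}

Lastly, we show that positive residue characteristic is necessary.

\begin{introthm}\label{thm:D}
Let $K$ be a complete discretely valued field of characteristic zero. If $K$ has residue characteristic zero, then every surface $X$ of Hopf type over $K$ satisfies $H^0(X,\omega_X^m)\neq0$ for some integer $m\ne0$.

Consequently, an Inoue surface over $K$ exists if and only if the residue characteristic of $K$ is positive.
\end{introthm}

We do not classify all $p$-adic Inoue surfaces, and we do not treat fields of positive characteristic.

\smallskip

Several ingredients have a history. Building compact manifolds from contracting self-maps goes back to Hopf and Ma.~Kato \cite{Kat}. The embedding of $\varprojlim E$ as our attractor is a variant of the map from the universal cover of a $p$-divisible group to its universal vector extension, see \cite{Col} and \cite[\S3.2]{SW}. The ruled surfaces in Theorem \ref{thm:A} are known as elliptic surfaces with one wild fiber \cite{KU}. Our proof that there are no subvarieties is an intersection-theoretic counterpart of the positivity argument in \cite{OV}. Theorem \ref{thm:D} relies on Bogomolov's theorem and on Steenbrink's limit mixed Hodge structure.

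\medskip

Section \ref{sec:basics} collects the background. Section \ref{sec:construction} contains the construction, and Section \ref{sec:models} gives the semistable models and the uniformization. In Section \ref{sec:geometry} we study the geometry of the new spaces and prove Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}. Theorem \ref{thm:D} is proved in Section \ref{sec:zero}.

\section{Basics}\label{sec:basics}

\subsection{Analytic spaces}

Let $K$ be a complete discretely valued field of characteristic zero, and $\C_K$ its completed algebraic closure. We use good strictly analytic spaces in the sense of Berkovich \cite{Ber}. Smooth spaces have no boundary, so a compact separated smooth space is proper and corresponds to a smooth proper rigid variety. We use freely GAGA, Serre duality, and finiteness and base change for coherent cohomology. A \emph{subvariety} of $X$ is an irreducible closed analytic subset of $X_{\C_K}$.

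For a smooth analytic space $V$ we write $H^i(V)$ for the hypercohomology of $\Omega_V^\bullet$, and $H^i_D(V)$ for the hypercohomology with supports in a closed subset $D$. For $X$ smooth and proper over $\Q_p$, Scholze \cite[Corollary 1.8]{Sch} proved that
\begin{equation}\label{eq:hodge}
\dim H^r(X)=\sum_{i+j=r}h^{i,j}(X),\qquad\text{where } h^{i,j}(X)=\dim H^j(X,\Omega^i_X),
\end{equation}
and that this number is the $r$-th $p$-adic \'etale Betti number.

\begin{lem}\label{lem:poincare}
Let $\pi:V\to B$ be a morphism of smooth spaces with $B$ proper. Assume that over each member of a finite affinoid covering of $B$, the space $V$ is a product with an open disc. Then $\pi^*:H^i(B)\to H^i(V)$ is an isomorphism.
\end{lem}

\begin{proof}
By the \v Cech spectral sequence it suffices to treat the product of an affinoid with an open disc. This product is quasi-Stein, so its cohomology is computed by global forms. Termwise integration in the disc coordinate preserves convergence on the open disc, and gives the usual homotopy.
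\end{proof}

\subsection{Isogenies}

Let $A$ be an abelian scheme of relative dimension $g\geq1$ over $\Z_p$. An endomorphism $\varphi$ has a monic characteristic polynomial $\chi_\varphi\in\Z[x]$ of degree $2g$, with constant term $\deg\varphi$. The eigenvalues of $\varphi^*$ on $H^j$ are the products of $j$ of the $2g$ roots of $\chi_\varphi$. Here $H^j$ is the de Rham cohomology of the generic fiber, or the $\ell$-adic cohomology of a geometric fiber.

\begin{lem}\label{lem:eigen}
Assume that $\deg\varphi=p$ and that $\chi_\varphi$ is irreducible over $\Q$. Let $n\ge1$.
\begin{enumerate}[(a)]
\item On $H^j$, the operator $(\varphi^n)^*$ has the eigenvalue $1$ only for $j=0$, and the eigenvalue $p^n$ only for $j=2g$.
\item A geometric fiber of $A$ has no non-trivial $\varphi$-stable abelian subvariety.
\end{enumerate}
\end{lem}

\begin{proof}
The roots of $\chi_\varphi$ are algebraic integers of norm $p$, so they are not units. Hence no non-empty product of them is a root of unity. This proves the first claim of (a), and the second follows by considering the complementary product. A non-trivial stable abelian subvariety would give a proper factor of $\chi_\varphi$.
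\end{proof}

\subsection{Complex surfaces}

We need the following form of the classification, see \cite{BHPV,Ino,LYZ,Tel}.

\begin{thm}\label{thm:complex}
A compact complex surface $S$ with $b_1=1$ and $b_2=0$ is a Hopf surface, an elliptic surface over $\mathbb P^1$ of Kodaira dimension $0$ or $1$, or an Inoue surface.

An Inoue surface is a fiber bundle over the circle. The fiber $M$ is a $3$-torus or a Heisenberg nilmanifold. The monodromy acts on $H_1(M,\Z)/\mathrm{torsion}$, which has rank $3$ or $2$ respectively, by a matrix whose characteristic polynomial is irreducible over $\Q$ and has a real root.
\end{thm}

\section{Inoue manifolds and contracting isogenies}\label{sec:construction}

In Sections \ref{sec:construction}--\ref{sec:geometry} the ground field is $\Q_p$, with $|p|=1/p$, and $k=\F_p$. For a $\Z_p$-scheme $V$, we write $V^\an$ for the analytification of its generic fiber.

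\subsection{General case}\label{ssec:general}

\begin{defi}
A \emph{contracting embedding} is a pair $(U,\Phi)$, where $U$ is a non-compact smooth separated space, and $\Phi:U\to U$ is an open immersion whose image lies in a compact subset $D$ of $U$. Its \emph{attractor} is the compact set $\Lambda=\bigcap_j\Phi^j(U)=\bigcap_j\Phi^j(D)$.
\end{defi}

Let $\wt U$ be the direct limit of $U\xrightarrow{\Phi}U\xrightarrow{\Phi}\cdots$. It is smooth and separated, it contains $U$, and $\Phi$ extends to an automorphism of it. Set $\wt X=\wt U\setminus\Lambda$.

\begin{prop}\label{prop:quotient}
For every $n\ge1$, the quotient $X_n=\wt X/\langle\Phi^n\rangle$ is smooth and proper.
\end{prop}

\begin{proof}
The space $\wt X$ is the disjoint union of the sets $\Phi^j(U)\setminus\Phi^{j+1}(U)$ for $j\in\Z$, and $\Phi$ shifts the index $j$. The open sets $\Phi^{-j}(U)\setminus\Phi^j(D)$ increase to $\wt X$, so a compact subset meets only finitely many of these pieces. Hence the action is free and properly discontinuous, and $X_n$ is a smooth space. It is separated because the graphs of the $\Phi^{j}$ form a locally finite family of disjoint closed subspaces of $\wt X\times\wt X$. It is compact because the compact set $D\setminus\Phi^{n+1}(U)$ meets every orbit.
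\end{proof}

When $U$ is a ball and $\Lambda$ is a point, the $X_n$ are Hopf manifolds. We now produce examples with a much larger attractor.

\subsection{Contracting isogenies}

\begin{defi}\label{def:datum}
An \emph{Inoue datum} is a triple $(A,\varphi,\xi)$, where $A$ is an abelian scheme of relative dimension $g\ge1$ over $\Z_p$, and
\begin{enumerate}[(a)]
\item $\varphi:A\to A$ is an \'etale isogeny of degree $p$ with $\chi_\varphi$ irreducible over $\Q$;
\item $\xi\in H^1(A,\cO_A)$ is non-zero modulo $p$, and $\varphi^*\xi=c\,\xi$ with $c\in p\Z_p^\times$.
\end{enumerate}
\end{defi}

Fix an Inoue datum. Since $H^1(A,\cO_A)=\operatorname{Ext}^1(A,\mathbb G_a)$, the class $\xi$ defines an extension of commutative group schemes
\[
0\to\mathbb G_a\to G\xrightarrow{\ \pi\ }A\to0 .
\]
By (b) there is an endomorphism $\Phi$ of $G$ which induces $\varphi$ on $A$ and $c$ on $\mathbb G_a$. Zariski locally on $A$ there are fiber coordinates $w$ on $G$, and any two of them differ by a regular function on the base. In such coordinates
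\begin{equation}\label{eq:local}
\Phi(x,w)=\big(\varphi(x),\,cw+s(x)\big),
\end{equation}
where $s$ is a regular function on an open subscheme of $A$.

Let $\pi:P\to A$ be the $\mathbb P^1$-bundle obtained by adding to $G$ the section at infinity $\Sigma$. The normal bundle of $\Sigma$ is trivial, because the local equations $1/w$ agree to first order. By \eqref{eq:local}, $\Phi$ extends over $\Q_p$ to a finite \'etale self-map of $P_{\Q_p}$ of degree $p$, and the preimage of $\Sigma$ is $\Sigma$.

On the special fiber $c$ vanishes. Hence $\Phi_k=\sigma\circ\pi$ for a homomorphism $\sigma:A_k\to G_k$ with $\pi\circ\sigma=\varphi_k$.

\begin{lem}\label{lem:F}
The map $\sigma$ is a closed immersion. Its image $F$ is a smooth divisor of $P_k$, disjoint from $\Sigma_k$ and linearly equivalent to $p\Sigma_k$.
\end{lem}

\begin{proof}
The kernel of $\sigma$ lies in $\ker\varphi_k$, which is \'etale of prime order. If the two were equal, $\sigma$ would descend to a section of $G_k\to A_k$, and $\xi$ would vanish modulo $p$. So $\ker\sigma$ is trivial. The divisor $F-p\Sigma_k$ has degree zero on the fibers of $\pi$, so its line bundle comes from $A_k$. Restricting to $\Sigma_k$ shows that this line bundle is trivial.
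\end{proof}

For a point of $G^\an$ over $x\in A^\an$, choose the coordinate $w$ on a neighborhood of the reduction $\bar x\in A_k$. Then $\max(1,|w|)$ does not depend on the choice, and it is a continuous function on $G^\an$. Set
\[
D=\{|w|\le1\},\qquad U=\{|w|<p\}.
\]
The set $U$ is an open subgroup of $G^\an$. The set $D$ is compact, and it is the generic fiber of the $p$-adic completion $\fG$ of $G$.

\begin{prop}\label{prop:solenoid}
The map $\Phi$ sends $U$ isomorphically onto the set of points of $D$ whose reduction lies in $F$. In particular, $(U,\Phi)$ is a contracting embedding.
\end{prop}

\begin{proof}
Since $\Phi$ is \'etale on $G^\an$, it suffices to check bijectivity on points with values in an arbitrary complete algebraically closed field. If $|w|<p$ then $|cw|<1$. So by \eqref{eq:local}, the point $\Phi(x,w)$ lies in $D$ and reduces to $\sigma(\bar x)$.

Conversely, let $(x',w')\in D$ reduce to a point of $F$. By Lemma \ref{lem:F}, this point is $\sigma(\bar x)$ for a unique $\bar x$. As $\varphi$ is \'etale over $\Z_p$, there is a unique lift $x$ of $\bar x$ with $\varphi(x)=x'$. Then $|w'-s(x)|<1$, so the unique solution $w$ of $cw+s(x)=w'$ satisfies $|w|<p$.
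\end{proof}

\begin{defi}
The smooth proper spaces $X_n$ given by Proposition \ref{prop:quotient} are the \emph{Inoue manifolds} of the datum $(A,\varphi,\xi)$. They have dimension $d=g+1$.
\end{defi}

\subsection{Explicit construction}

\begin{ex}
Take $p=5$ and $A:y^2=x^3-x$. Let $i\in\Z_5$ be the square root of $-1$ congruent to $2$, and let $[i](x,y)=(-x,iy)$. The isogeny $\varphi=2+[i]$ has degree $5$. It is \'etale, as it multiplies $dx/y$ by the unit $2+i$. It multiplies a generator $\xi$ of $H^1(A,\cO_A)$ by $c=2-i$. So $(A,\varphi,\xi)$ is an Inoue datum.
\end{ex}

\begin{prop}\label{prop:exist}
Inoue data exist for every prime $p$ and every $g\ge1$.
\end{prop}

\begin{proof}
By Deuring's theorem there is an ordinary elliptic curve over $\F_p$. Let $E$ be its Serre--Tate canonical lift to $\Z_p$, to which all endomorphisms lift \cite[Appendix]{Mes}. The lift $v$ of the Verschiebung is \'etale of degree $p$, and it generates an imaginary quadratic field. It acts on $H^0(E,\Omega^1)$ by a unit $u$, and therefore on $H^1(E,\cO_E)$ by $p/u$. This settles the case $g=1$.

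For $g\ge2$, let $A=E^g$ and let $\varphi$ be the companion matrix of
\[
f(x)=x^g+bx+v,
\]
where $b$ is a large integer prime to $p$. Its determinant is $\pm v$, so $\varphi$ is \'etale of degree $p$. Moreover $\chi_\varphi=f\bar f$.

Embed $\Q(v)$ in $\C$. The constant term of a non-constant monic factor of $f$ over $\Q(v)$ divides $v$. So such a factor has a root of modulus at most $\sqrt p$. By Rouch\'e's theorem, $f$ has only one root of modulus less than $p$ when $b$ is large. Hence $f$ is irreducible over $\Q(v)$. Since $f\ne\bar f$, the polynomial $\chi_\varphi$ is irreducible over $\Q$.

Finally, $\varphi^*$ has characteristic polynomial $x^g+bx+p/u$ on the free module $H^1(A,\cO_A)$. By Hensel's lemma this polynomial has a root $c\in p\Z_p^\times$. We take for $\xi$ a primitive eigenvector.
\end{proof}

\section{Models and uniformization}\label{sec:models}

\subsection{Semistable models}

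Let $\fG'\to\fG$ be the blow-up of $F$. It is strictly semistable. Its special fiber is the union of the strict transform $Y'\cong G_k$ and the exceptional divisor $Y''$, which meet along $F$.

\begin{lem}\label{lem:blowup}
The map $\Phi$ lifts to an isomorphism $\fG\to\fG'\setminus Y'$. On special fibers, this isomorphism extends to an isomorphism $P_k\to Y''$ which sends the point of $\Sigma_k$ over $x$ to $\sigma(x)$.
\end{lem}

\begin{proof}
Factor $\Phi$ as $G\xrightarrow{\alpha}\varphi^*G\xrightarrow{\beta}G$, where $\beta$ is the base change of $\varphi$, and $\alpha(x,w)=(x,cw+s(x))$. On $\varphi^*G$ use the fiber coordinate $z=w-s(x)$. The equations $z=p=0$ define a section $F'$ over $A_k$, which the \'etale map $\beta$ sends isomorphically onto $F$. So $F'$ is open and closed in $\beta^{-1}(F)$. Near $F'$, the map $\beta$ therefore induces an \'etale map between the blow-ups of $F'$ and of $F$, which is an isomorphism on exceptional divisors.

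In the blow-up of $F'$, the complement of the strict transform of the special fiber is the chart with coordinates $(x,z/c)$. The map $\alpha$ identifies $G$ with this chart. Thus $\Phi$ lifts to an \'etale map $\fG\to\fG'\setminus Y'$. This lift is an isomorphism on special fibers, so it is an isomorphism. On special fibers it is a map of affine line bundles over $\sigma:A_k\to F$, which gives the last claim.
\end{proof}

\begin{prop}\label{prop:model}
The space $\wt X$ has a strictly semistable model $\wt\fX$ over $\Z_p$ on which $\Phi$ acts. Its special fiber is a chain of copies $Y_j$ of $P_k$, for $j\in\Z$, and $\Phi:Y_j\to Y_{j+1}$ is the identity of $P_k$. The point $\sigma(x)\in F\subset Y_j$ is glued to the point of $\Sigma_k\subset Y_{j+1}$ over $x$.

For $n\ge2$, the space $X_n$ has a strictly semistable model whose special fiber is a cycle of $n$ copies of $P_k$.
\end{prop}

\begin{proof}
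Let $\mathfrak E=\fG'\setminus\Phi(F)$, where $\Phi$ is the lift from Lemma \ref{lem:blowup}. It contains two disjoint open copies of $\fG\setminus F$, namely $\mathfrak E\setminus Y''$ and its image $\mathfrak E\setminus Y'$ under $\Phi$. By Proposition \ref{prop:solenoid}, the generic fibers of $\mathfrak E$ and of these two open subsets are
\[
D\setminus\Phi^2(U),\qquad D\setminus\Phi(U),\qquad \Phi(D)\setminus\Phi^2(U).
\]
Take copies $\mathfrak E_j$ of $\mathfrak E$ for $j\in\Z$, and glue the second open subset of $\mathfrak E_j$ to the first one of $\mathfrak E_{j+1}$. On generic fibers this is the locally finite covering of $\wt X$ by the translates of $D\setminus\Phi^2(U)$. The description of the special fiber follows from Lemma \ref{lem:blowup}. For $X_n$, glue in the same way with $j\in\Z/n$.
\end{proof}

\begin{cor}\label{cor:circle}
The spaces $\wt X$ and $X_n$ are geometrically connected, and every bounded analytic function on $\wt X$ is constant. For $n\ge2$, the space $X_n$ deformation retracts to a circle and has universal cover $\wt X$, both over $\Q_p$ and over $\C_p$.
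\end{cor}

\begin{proof}
The generic fiber of a strictly semistable model deformation retracts to the dual complex, also after extension of scalars \cite{Ber2}. This gives the topological claims. Since the special fiber is reduced, a function with $|f|\le1$ is a section of $\cO_{\wt\fX}$. Its reduction is a constant, because the $Y_j$ are proper and the chain is connected. Subtracting a lift of this constant, dividing by $p$ and repeating, we get $f\in\Z_p$.
\end{proof}

\subsection{Connection to Drinfeld's half-plane}

The next statement explains the analogy with Inoue's construction. It is not used later. Let $\hat A=\varprojlim_\varphi A(\C_p)$, on which $\varphi$ acts bijectively.

\begin{prop}
There is an embedding of groups $\iota:\Q_p\to\hat A$ with $\iota(cv)=\varphi(\iota(v))$, and a bijection
\[
X_n(\C_p)\cong\big((\C_p\setminus\Q_p)\times\hat A\big)\big/(\Q_p\rtimes\Z).
\]
Here $v\in\Q_p$ sends $(w,a)$ to $(w+v,a-\iota(v))$, and $1\in\Z$ sends it to $(c^nw,\varphi^na)$.
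\end{prop}

\begin{proof}
We work with $\C_p$-points. For $(x_j)\in\hat A$, the sets $\Phi^j(D\cap\pi^{-1}(x_j))$ are nested discs of radius $p^{-j}$ in the fiber over $x_0$. They meet in a single point. Hence $\lambda\mapsto(\pi\Phi^{-j}\lambda)_j$ is an isomorphism of groups $\Lambda\to\hat A$.

The group $T=\Lambda\cap\pi^{-1}(0)$ is a closed subgroup of $\cO_{\C_p}$. The map $\pi\Phi^{-1}$ sends it onto $\ker\varphi$, with kernel $cT=pT$. Therefore $T=\Z_p\varepsilon$ for some $\varepsilon\ne0$.

In the group $\wt U$, the union of the discs $\Phi^{-j}(U\cap\pi^{-1}(0))$ is a copy of $\C_p$. This subgroup and $\Lambda$ generate $\wt U$, and they meet in $\Q_p\varepsilon$. After rescaling $w$ by $\varepsilon$ we get $\wt U=(\C_p\times\hat A)/\Q_p$, with $\Lambda$ the image of $\Q_p\times\hat A$.
\end{proof}

\section{Geometry of Inoue manifolds}\label{sec:geometry}

\subsection{Hodge numbers}

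\begin{prop}\label{prop:hodge}
Every Inoue manifold $X_n$ is of Hopf type.
\end{prop}

\begin{proof}
Write $\Psi=\Phi^n$ and $\psi=\varphi^n$. In this proof $A$ and $P$ stand for $A^\an$ and $P^\an$. Set $S=U\setminus\Psi(D)$ and $W=U\setminus D$. Every orbit of $\Psi$ in $\wt X$ meets $S$. If $y$ and $\Psi^j(y)$ both lie in $S$ with $j\ge1$, then $j=1$ and $y\in W$. So $X_n$ is obtained from $S$ by identifying the disjoint open subsets $W$ and $\Psi(W)$. This gives a Mayer--Vietoris sequence
\begin{equation}\label{eq:MV}
\cdots\to H^i(X_n)\to H^i(S)\xrightarrow{\ r-\Psi^*\ }H^i(W)\to H^{i+1}(X_n)\to\cdots,
\end{equation}
where $r$ denotes restriction.

Both $U$ and $P\setminus D$ are bundles of open discs over $A$. By Lemma \ref{lem:poincare} they have the cohomology of $A$. We also have $H^i(P)=\pi^*H^i(A)\oplus[\Sigma]\cdot\pi^*H^{i-2}(A)$. The class $[\Sigma]$ vanishes on $U$. It vanishes on $\Sigma$, whose normal bundle is trivial, and hence on $P\setminus D$. By the long exact sequence of the pair $(P,P\setminus D)$, forgetting supports is an isomorphism
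\begin{equation}\label{eq:supp}
H^i_D(U)=H^i_D(P)\xrightarrow{\ \sim\ }[\Sigma]\cdot\pi^*H^{i-2}(A).
\end{equation}
In particular $H^i_D(U)\to H^i(U)$ is zero. So is $H^i_{\Psi(D)}(U)\to H^i(U)$, which factors through it. We obtain short exact sequences
\begin{gather*}
0\to H^i(U)\to H^i(S)\to H^{i+1}_{\Psi(D)}(U)\to0,\\
0\to H^i(U)\to H^i(W)\to H^{i+1}_{D}(U)\to0,
\end{gather*}
and $r-\Psi^*$ maps the first to the second.

On the left-hand terms this map is $1-\psi^*$ acting on $H^i(A)$. On the right-hand terms $\Psi^*$ is an isomorphism by excision, and the map is $(\Psi_!-1)\circ\Psi^*$, where $\Psi_!=r\circ(\Psi^*)^{-1}$.

To compute $\Psi_!$, let $\bar\Psi:P\to P$ be the finite \'etale extension of $\Psi$. Since $\Psi$ is injective on $U$, the set $D$ is open and closed in $\bar\Psi^{-1}(\Psi(D))$. On classes supported on $D$, the trace $\bar\Psi_*$ is therefore $(\Psi^*)^{-1}$. The trace commutes with forgetting supports, so under \eqref{eq:supp} the operator $\Psi_!$ is the restriction of $\bar\Psi_*$. Now $\bar\Psi_*\bar\Psi^*=p^n$ and $\bar\Psi^*[\Sigma]=[\Sigma]$. Hence $\Psi_!$ acts on $H^{i+1}_D(U)\cong H^{i-1}(A)$ as $p^n(\psi^*)^{-1}$.

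By Lemma \ref{lem:eigen}, the map $r-\Psi^*$ in \eqref{eq:MV} is bijective unless $i=0$ or $i=2g+1$. In these two cases its kernel and cokernel have dimension one. Thus $H^i(X_n)$ has dimension one for $i=0,1,2d-1,2d$, and vanishes otherwise.

The covering $\wt X\to X_n$ defines a class in $H^1(X_n,\Z)$. If its image in $H^1(X_n,\cO)$ were zero, there would be an analytic function $f$ on $\wt X$ with $f\circ\Psi=f+1$. Then $\max(1,|f|)$ would be $\Psi$-invariant, so $f$ would be bounded. This contradicts Corollary \ref{cor:circle}. Hence $h^{0,1}\geq1$, and we conclude by \eqref{eq:hodge} and Serre duality.
\end{proof}

\subsection{Subvarieties}

Let $K$ be any complete discretely valued extension of $\Q_p$.

\begin{lem}\label{lem:nocurve}
The algebraic group $G_{\C_K}$ contains no complete curve.
\end{lem}

\begin{proof}
The normalization $\Gamma$ of such a curve has a non-constant map to $A_{\C_K}$ which pulls $\xi$ back to zero. Let $B\ne0$ be the image of the Jacobian of $\Gamma$ in $A_{\C_K}$. In characteristic zero, a surjection of abelian varieties is injective on $H^1(\cO)$. Hence $\xi|_B=0$. Since $\varphi^*\xi=c\xi$, the same fact shows that $\xi$ vanishes on $B+\varphi(B)+\dots+\varphi^j(B)$ for all $j$. For large $j$ this sum is $\varphi$-stable, so it is $A_{\C_K}$ by Lemma \ref{lem:eigen}. This contradicts $\xi\neq0$.
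\end{proof}

\begin{prop}\label{prop:nosub}
The only subvarieties of $(X_n)_{K}$ are points and the whole space.
\end{prop}

\begin{proof}
Since $X_n\to X_1$ is finite, we may take $n=1$. Suppose that there is a subvariety of dimension $m$ with $1\le m\le g$, and let $Z$ be its preimage in $\wt X_{\C_K}$. Write $O=\cO_{\C_K}$, and let $\fZ$ be the closure of $Z$ in $\wt\fX_O$. It is $\Phi$-invariant, flat over $O$, and locally topologically of finite presentation \cite[\S1]{BL}. Its special fiber $Z_s$ has pure dimension $m$. We shall show that $Z_s$ cannot cross the double locus.

\smallskip
\emph{Step 1: a balancing condition.} The sheaf $\cF=\cO_\fZ\otimes\cO_{Y_0}$ is finitely presented on $P_k\otimes O/p$. By invariance, $\cO_\fZ\otimes\cO_{Y_1}$ is the same sheaf. The local equations of the Cartier divisors $Y_0$ and $Y_1$ divide $p$, so neither is a zero divisor on $\cO_\fZ$. Hence the Koszul complex
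\[
\cO_\fZ(-Y_0-Y_1)\to\cO_\fZ(-Y_0)\oplus\cO_\fZ(-Y_1)\to\cO_\fZ
\]
is quasi-isomorphic both to $\cF(-F)\to\cF$ on $Y_0$ and to $\cF(-\Sigma)\to\cF$ on $Y_1$. So these two maps have isomorphic kernels and isomorphic cokernels, as sheaves on $(Y_0\cap Y_1)\otimes O/p=A_k\otimes O/p$.

The ring $O/p$ is the union of the Artin rings $\cO_L/p$, for $L/K$ finite, and it is faithfully flat over each of them. So $\cF$ and the two isomorphisms descend to some $\cO_L/p$. This ring is a finite algebra over a copy $k'$ of its residue field. Pushing forward, we get a coherent sheaf $\cG$ on $P_{k'}$ whose geometric support is $Z_s\cap Y_0$. Since $\pi\circ\sigma=\varphi$, every line bundle $H$ on $A_{k'}$ satisfies
\[
\chi(\cG\otimes\pi^*H)-\chi(\cG(-F)\otimes\pi^*H)=\chi(\cG\otimes\pi^*\varphi^*H)-\chi(\cG(-\Sigma)\otimes\pi^*\varphi^*H).
\]
Let $\gamma$ be the effective $m$-cycle of $\cG$. Replace $H$ by $H^t$ and compare the coefficients of $t^{m-1}$. This gives
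\[
F\cdot(\pi^*H)^{m-1}\cdot\gamma=\Sigma\cdot(\pi^*\varphi^*H)^{m-1}\cdot\gamma .
\]
Set $\zeta=\pi_*(\Sigma\cdot\gamma)$, a cycle class of dimension $m-1$ on $A_{k'}$. Since $F\sim p\Sigma$, we obtain
\begin{equation}\label{eq:balance}
(\varphi^*H)^{m-1}\cdot\zeta=p\;H^{m-1}\cdot\zeta\qquad\text{for every }H.
\end{equation}

\smallskip
\emph{Step 2: vanishing.} Take $H$ ample, and let $\eta=c_1(H)^{m-1}$ in geometric $\ell$-adic cohomology. Applying \eqref{eq:balance} to the successive pull-backs of $H$ gives $(\varphi^j)^*\eta\cdot\zeta=p^j\,\eta\cdot\zeta$ for all $j\ge0$. Let $Q$ be the characteristic polynomial of $\varphi^*$ on $H^{2m-2}$. Then
\[
0=Q(\varphi^*)\eta\cdot\zeta=Q(p)\;\eta\cdot\zeta .
\]
As $2m-2<2g$, Lemma \ref{lem:eigen} gives $Q(p)\ne0$. Therefore
\[
\Theta\cdot(\pi^*H)^{m-1}\cdot\gamma=0\qquad\text{for }\Theta=\Sigma\text{ and for }\Theta=F.
\]
In both cases $\Theta$ has trivial normal bundle, and $\pi^*H$ is ample on $\Theta$. So a component of $\gamma$ contributes zero if it is contained in $\Theta$ or disjoint from it, and contributes positively otherwise. The last case therefore does not occur.

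\smallskip
\emph{Step 3: conclusion.} By Step 2 and invariance, every irreducible component of $Z_s$ either lies in one of the double loci $Y_j\cap Y_{j+1}$ or is disjoint from all of them. So every connected component of $Z_s$ lies in a single $Y_j$. It follows that $Z$ has a non-empty compact open subset $Z'$. After applying a power of $\Phi$, we may assume that $Z'$ lies in $(U\setminus\Lambda)_{\C_K}$, which is open in $P^\an_{\C_K}$. Being compact, $Z'$ is then a closed analytic subset of $P^\an_{\C_K}$ disjoint from $\Sigma$. By GAGA it is a projective algebraic subset of $G_{\C_K}$ of dimension $m\ge1$. This contradicts Lemma \ref{lem:nocurve}.
\end{proof}

\subsection{Line bundles and rigidity}

In the rest of this section we extend scalars to $\C_p$. For $\lambda\in\C_p^*$, let $L_\lambda$ be the \emph{flat} line bundle on $X_n$ whose sections are the functions $f$ on open subsets of $\wt X$ with $f\circ\Phi^n=\lambda f$.

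\begin{lem}\label{lem:flat}
If $\lambda\ne1$, then $H^0(X_n,L_\lambda)=0$.
\end{lem}

\begin{proof}
A non-zero section $f$ has no zeros, by Proposition \ref{prop:nosub}. So $df/f$ is a global $1$-form on $X_n$, and it vanishes by Proposition \ref{prop:hodge}. Then $f$ is constant and $\lambda=1$.
\end{proof}

Let $\omega\neq0$ be a translation-invariant form on $G$ with $\Phi^*\omega=\lambda\omega$. This relation extends $\omega$ from $U$ to $\wt U$, and $\omega$ then spans a line bundle on $X_n$ isomorphic to $L_{\lambda^{-n}}$. For the invariant volume form we get
\begin{equation}\label{eq:canonical}
\omega_{X_n}\cong L_{\kappa^{-n}},\qquad \kappa=c\cdot\det(\varphi\mid\operatorname{Lie}A)\in p\Z_p^\times .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take an Inoue datum with $g=d-1$, which exists by Proposition \ref{prop:exist}. For $n\ge2$, the spaces $X_n$ have the stated properties by Corollary \ref{cor:circle} and Propositions \ref{prop:hodge} and \ref{prop:nosub}.

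Since $\wt X$ is the universal cover of $X_n$, the family $(L_\lambda)$ is intrinsic to $X_n$ up to $\lambda\mapsto\lambda^{-1}$. Its members are pairwise non-isomorphic by Lemma \ref{lem:flat}. So by \eqref{eq:canonical}, the space $X_n$ determines $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $g=1$ and $n\ge2$ above. By \eqref{eq:canonical} and Lemma \ref{lem:flat}, all plurigenera of $X_n$ vanish. So the $X_n$ are pairwise non-isomorphic Inoue surfaces, and (a) is Proposition \ref{prop:model}.

On invariant $1$-forms, $\Phi^*$ has the eigenvalues $u=p/c$ and $c$. These are the two distinct roots of $\chi_\varphi$. Hence
\[
T_{X_n}=L_{u^n}\oplus L_{c^n},\qquad\omega_{X_n}=L_{p^{-n}}.
\]
By Lemma \ref{lem:flat} and Serre duality, $H^0(L_\lambda)=H^2(L_\lambda)=0$ unless $\lambda\in\{1,p^{-n}\}$. The $L_\lambda$ form a family over $\mathbb G_m$, so $\chi(L_\lambda)=\chi(\cO)=0$, and $H^1(L_\lambda)$ then vanishes too. Since $u^n$ and $c^n$ are algebraic integers and not units, they differ from $1$ and $p^{-n}$. This proves (b).
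\end{proof}

\subsection{Fundamental groups}

Let $g=1$, and write $\psi=\varphi^n$. For a prime $\ell\ne p$, consider the finite group
\[
Q_\ell=A[\ell]\rtimes\langle\psi\rangle,\qquad\text{where }\langle\psi\rangle\subset\operatorname{GL}(A[\ell])\cong\operatorname{GL}_2(\F_\ell).
\]

\begin{lem}\label{lem:covers}
The surface $X_n$ has a connected finite \'etale Galois cover with group $Q_\ell$.
\end{lem}

\begin{proof}
Multiplication by $\ell$ preserves $\max(1,|w|)$. So it is a Galois cover $U\to U$ with group $G[\ell]\cong A[\ell]$, and it commutes with $\Phi$. Since $\Phi$ permutes $G[\ell]$, each subgroup $\Phi^j(U)$ contains $G[\ell]$ and is its own preimage. We get a Galois cover $\wt X\to\wt X$. Its composite with $\wt X\to X_n$ is the quotient by $A[\ell]\rtimes\Z$, and this group surjects onto $Q_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Suppose that $S$ exists. By Lemma \ref{lem:covers}, $\Gamma=\pi_1(S)$ surjects onto $Q_\ell$ for all $\ell\ne p$. For fixed $e\ge1$ and large $\ell$, the operator $\psi^e-1$ is invertible on $A[\ell]$. We go through the cases of Theorem \ref{thm:complex}.

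Assume that $S$ is a Hopf surface or an elliptic surface. Then $\Gamma$ has an abelian normal subgroup $N$ whose image in $\Gamma^{\mathrm{ab}}$ has finite index $e$. For a Hopf surface this holds because $\Gamma$ is virtually cyclic. For an elliptic surface, take the image of the fundamental group of a smooth fiber. Then $\Gamma/N$ is an orbifold fundamental group of genus zero, whose abelianization is finite. The image of $N$ in $Q_\ell$ is abelian and normal, and it contains an element $y$ over $\psi^e$. So for large $\ell$ it contains $[y,A[\ell]]=A[\ell]$. But $y$ does not commute with $A[\ell]$, a contradiction.

Assume that $S$ is an Inoue surface, so that $\Gamma=\pi_1(M)\rtimes\Z$. For large $\ell$, the image of $\pi_1(M)$ in $Q_\ell$ is nilpotent and contains $[Q_\ell,Q_\ell]=A[\ell]$. It therefore acts unipotently on $A[\ell]$. As $\psi$ is semisimple modulo large $\ell$, this image equals $A[\ell]$. So $A[\ell]$ is a quotient of $H_1(M,\Z)/\mathrm{torsion}$, and the monodromy acts on it as a generator of $\langle\psi\rangle$.

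If the rank is $3$, an irreducible cubic has a quadratic factor modulo every large prime, which contradicts Chebotarev's theorem. If the rank is $2$, a generator of $\langle\psi\rangle$ has determinant $\pm1$. Then $p^n=\det\psi\equiv\pm1$ modulo every large prime, which is false.
\end{proof}

\section{Residue characteristic zero}\label{sec:zero}

We first find an obstruction to degenerating complex Inoue surfaces. We then transfer it to $\C((t))$ by approximation.

\subsection{Degenerations of complex Inoue surfaces}

\begin{prop}\label{prop:nodeg}
Let $\cX\to\mathbb D$ be a proper holomorphic map from a complex threefold to a disc, smooth outside $0$. Assume that the central fiber $Y$ is a reduced simple normal crossing divisor with projective components. Then the fibers $X_t$, $t\ne0$, are not diffeomorphic to an Inoue surface.
\end{prop}

\begin{proof}
Assume that they are, and shrink $\mathbb D$ so that $\cX$ retracts to $Y$. Let $\Delta$ be the dual complex of $Y$, and set $\Omega^\bullet_{\log}=\Omega^\bullet_{\cX/\mathbb D}(\log Y)|_Y$. We use the following facts from Steenbrink's theory, see \cite{Ste} and \cite[\S11.2]{PS}. They require the components of $Y$ to be K\"ahler, but not $\cX$.
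\begin{enumerate}[(i)]
\item The complex $\Omega^\bullet_{\log}$ is linked to the complex of nearby cycles by multiplicative quasi-isomorphisms, through $\Omega^\bullet_\cX(\log Y)[\log t]$. So it computes $H^*(X_t,\C)$, with its cup products and Massey products.
\item The groups $H^r(X_t,\R)$ carry mixed Hodge structures. The Hodge filtration comes from the stupid filtration of $\Omega_{\log}^\bullet$, whose spectral sequence degenerates at $E_1$.
\item Pull-back identifies $H^r(\Delta)$ with $W_0H^r$. The space $W_1H^1$ is the image of $H^1(Y)$, and $H^1/W_1$ is of type $(1,1)$.
\end{enumerate}

Since $b_1(X_t)=1$, we have $h^{0,1}(X_t)=1$. So $H^1(Y,\cO_Y)\ne0$ by semicontinuity. By (ii) and (iii), the line $H^1(X_t,\R)$ has weight $0$ and equals $H^1(\Delta,\R)$. Let $\wt\Delta\to\Delta$ be the connected infinite cyclic cover. It induces covers $\wt\cX$, $\wt Y$ and $\wt X_t$. The last one is connected, because $\pi_1(X_t)\to\pi_1(\Delta)$ is onto. So $\wt X_t$ is homotopy equivalent to the manifold $M$ of Theorem \ref{thm:complex}, and the deck transformation $\tau$ acts as the monodromy.

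Statements (i)--(iii) also hold for $\wt\cX$, compatibly with $\tau$. To see this, pull back Steenbrink's mixed Hodge complex from $Y$ to $\wt Y$. The closed strata of $\wt Y$ are copies of those of $Y$. So the cohomology of each graded piece is a product of real Hodge structures of one weight, with finitely many Hodge types. Deligne's proof of the degeneration of the two spectral sequences \cite[8.1.9]{Del} uses only that the filtrations are finite, that morphisms of Hodge structures are strict, and that those between different weights vanish. None of this needs finite dimension.

By (iii), the weight filtration on $H^1(\wt X_t)=H^1(M)$ is defined over $\Q$ and stable under $\tau$. The characteristic polynomial of $\tau$ is irreducible, so $H^1(M)$ is pure, of weight $0$, $1$ or $2$.

If $M$ is a torus, there are classes $a,b,c\in H^1(M)$ with $abc\ne0$. If $M$ is a Heisenberg manifold, all products of two classes of degree one vanish, and a basis $a,b$ of $H^1(M)$ satisfies $\langle a,a,b\rangle\, b\ne0$. This Massey product has no indeterminacy. We now exclude each weight.

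\smallskip
\emph{Weight $0$.} All classes of degree one come from $\wt\Delta$, and $H^2(\wt\Delta)$ injects into $H^2(M)$. So $abc$, respectively $\langle a,a,b\rangle\, b$, is already defined on $\wt\Delta$. It vanishes because $\dim\wt\Delta\le2$, a contradiction.

\emph{Weight $1$.} The operator $\tau$ has a simple real eigenvalue. Its eigenspace is a real Hodge structure of weight one and dimension one, which is impossible.

\emph{Weight $2$.} Now $H^1=F^1H^1$, so every class of degree one is represented by a closed global section of $\Omega^1_{\log}$ on $\wt Y$. Since $\Omega^3_{\log}=0$, we get $abc=0$, which excludes the torus. In the Heisenberg case, the form $a\wedge b$ has zero cohomology class. By the degeneration in (ii) it is zero as a form. As also $a\wedge a=0$, we get $\langle a,a,b\rangle=0$, a contradiction.
\end{proof}

\subsection{From formal to convergent families}

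\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $K$ have residue characteristic zero, and let $X$ be a surface of Hopf type over $K$. The hypothesis and the conclusion are invariant under extension of the ground field. By formal desingularization \cite{Tem} and the toroidal argument of \cite{KKMS}, we may assume that $X$ has a strictly semistable formal model $\fX$. This model is defined over $k_0[[t]]$ for a countable field $k_0$, so we may assume that $K=\C((t))$. The special fiber $Y$ is proper \cite{Lut}. Its components are smooth proper surfaces, so they are projective.

Consider the semiuniversal deformation of the compact complex space $Y$ \cite{Gra}. The formal deformation $\fX$ is induced by a formal arc in its base. Let $(B,0)$ be the smallest analytic subgerm containing this arc. The arc is then an \emph{injective} homomorphism $\cO_{B,0}\to\C[[t]]$. Let $\mathcal Y\to B$ be the induced flat family. We choose the representative $B$ irreducible, and so small that all fibers are connected and reduced, with hypersurface singularities.

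The sheaves $\omega^m_{\mathcal Y/B}$, for $m\in\Z$, are invertible. The sheaf $\Omega^1_{\mathcal Y/B}$ is also flat over $B$, being locally the cokernel of a map $\cO\to\cO^3$ which is injective on fibers. Near $0$, the cohomology of each of these sheaves is computed, compatibly with base change, by a bounded complex of finite free modules. By GAGA modulo each power of $t$, the same complex computes the cohomology on $\fX$. Since $\cO_{B,0}\to\C((t))$ is injective, we conclude that
\begin{equation}\label{eq:generic}
h^j(X,\omega_X^m)\ \text{ and }\ h^j(X,\Omega^1_X)\ \text{ equal the generic values over }B.
\end{equation}

By Artin's approximation theorem \cite{Art}, there is a convergent arc in $B$ which agrees with the formal one modulo $t^2$. Let $\cX\to\mathbb D$ be the induced family. Smoothness of the total space along $Y$ depends only on the deformation modulo $t^2$. So, after shrinking $\mathbb D$, the family $\cX$ satisfies the hypotheses of Proposition \ref{prop:nodeg}.

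In particular, the locus $B^\circ\subset B$ of smooth fibers is non-empty. It is Zariski open in $B$, hence connected, so all fibers over $B^\circ$ are diffeomorphic. By \eqref{eq:generic} the general one is of Hopf type. As the Fr\"olicher spectral sequence of a compact complex surface degenerates, they all have $b_1=1$ and $b_2=0$. None of them is an Inoue surface, by Proposition \ref{prop:nodeg}.

By Theorem \ref{thm:complex}, each fiber over $B^\circ$ has a pluricanonical section or is a Hopf surface. A primary Hopf surface has an anticanonical section. Indeed, $xy\,\partial_x\wedge\partial_y$ is invariant under a diagonal contraction, and $x^{r+1}\partial_x\wedge\partial_y$ is invariant under $(x,y)\mapsto(\lambda x,\lambda^ry+x^r)$. Taking norms, every Hopf surface has a non-zero section of some negative power of $\omega$.

Thus $B^\circ$ is covered by the countably many closed analytic subsets $\{h^0(\omega^m)>0\}$ of $B$, for $m\ne0$. By Baire's theorem one of them is all of $B$. For this $m$, \eqref{eq:generic} gives $H^0(X,\omega_X^m)\neq0$.

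A non-zero section of $\omega_X^m$ either vanishes along a curve or trivializes $\omega_X^m$. In the second case $X$ has Kodaira dimension $0$. So $X$ is not an Inoue surface.

Finally, suppose that $K$ has residue characteristic $p>0$. Then $K$ contains $\Q_p$. The surfaces of Theorem \ref{thm:A} remain Inoue surfaces over $K$, by Proposition \ref{prop:nosub}.
\end{proof}

\end{document}
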